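\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reach}{\operatorname{reach}}

\begin{document}

\title[A Weyl law for isolated singularities]{A Weyl law and an index
theorem for isolated real analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact real algebraic variety, or more generally a compact
subanalytic set, of any dimension and with isolated singularities. We give
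its regular part the induced metric and prove that $d+d^*$, with absolute
or relative ideal boundary conditions, has compact resolvent and obeys
Weyl's law. No normal form for the metric is assumed. Hence the
$L^2$-cohomology is finite dimensional, and the Gauss--Bonnet operator is
Fredholm, with index an Euler characteristic plus local terms. We also
bound the spectrum of the Hodge Laplacian on smooth real algebraic
manifolds of given degree, up to an arbitrarily small power of the reach.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a {\em closed} Riemannian manifold of dimension $n$, and let
$D=d+d^*$ act on its differential forms. Denote by $N_k(\lambda)$ the
number of eigenvalues $\le\lambda$ of $D^2$ on $k$-forms, and put
$c_{n,k}=\binom nk(2\pi)^{-n}\vol(B^n)$. The following classical result is
what gives $D$ an index.

\begin{theorem}\label{thm.closed}
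The operator $D$ has compact resolvent, and
$N_k(\lambda)\sim c_{n,k}\vol(M)\lambda^{n/2}$. In particular, its part
$D^+$ from even to odd forms is Fredholm.
\end{theorem}

On a non-compact manifold this can fail completely. For manifolds with
poly-cylindrical ends, which are interiors of manifolds with corners,
Monthubert and Nistor \cite{MN} replaced the Fredholm index by a
$K$-theory class. They computed this class by an embedding and showed that
it is the obstruction to invertible perturbations. From codimension two
on, even Fredholm perturbations can be obstructed \cite{CL,NSS}.

A main purpose of analysis on manifolds with corners is to reach singular
spaces by resolving them. This succeeds when the metric has a known model
near the singularities, as for cones, edges and polyhedra. A singular
point of a real algebraic variety also resolves to a manifold with
corners, possibly of high codimension. The induced metric, however, is not
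of the type studied in \cite{MN}, and it has no known normal form in
general. The one proposed after Hsiang and Pati \cite{HP} is established
up to dimension three \cite{BBGM}. One is thus left with the first
question of index theory, which goes back to Cheeger's work \cite{Ch1,Ch2}:
is $D^+$ Fredholm on a real algebraic variety? We show that it is whenever
the singularities are isolated.

{\em Throughout, $X\subset\RR^N$ is a compact subanalytic set, $\Sigma
\subset X$ is finite, and $X_0=X\smallsetminus\Sigma$ is a smooth
submanifold of dimension $n\ge1$, dense in $X$.} We fix a smooth metric $g$
on $X_0$ that is uniformly equivalent to the induced one. Our main result,
Theorem \ref{thm.Weyl}, says that Theorem \ref{thm.closed} holds on $X_0$:
\begin{equation}\label{eq.Weyl}
 N_k(\lambda)\sim c_{n,k}\vol(X_0)\,\lambda^{n/2},\qquad\lambda\to\infty .
\end{equation}
It holds for the maximal and for the minimal extension of $d$. It also
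holds if the volume form is multiplied by any power of the distance to
$\Sigma$, with no exceptional exponents. Theorem \ref{thm.index} draws the
consequences for the $L^2$-cohomology and the index. The same method gives
a uniform estimate for smooth varieties (Theorem \ref{thm.family}). If $Y$
is a compact nonsingular real algebraic manifold in the unit ball, with
reach at least $t\le1/2$, then
\begin{equation}\label{eq.uniform}
 N_k(\lambda)\le C\,(1+t^{-\eps}\lambda)^{n/2},
\end{equation}
where $C$ depends only on $\eps>0$, on $N$ and on the degree.

Let us compare this with earlier work. Cheeger \cite{Ch1,Ch2} treated
conical metrics and horns, and Grieser \cite{Gri} described the metrics of
real analytic surfaces. For complex projective varieties with isolated
singularities, the $L^2$-cohomology was computed by Hsiang--Pati and Nagase
\cite{HP,Na} for surfaces and by Ohsawa \cite{Oh} in general, by K\"ahler
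methods; see also \cite{GL}. On {\em functions}, Gromov \cite{Gro} proved
eigenvalue bounds like \eqref{eq.uniform}, with no factor $t^{-\eps}$, for
semialgebraic sets; see \cite{LT} for the complex case. Valette \cite{V21}
computed the $L^p$-cohomology of bounded subanalytic manifolds for $p$
large or close to $1$. To our knowledge, even the finite dimensionality of
the $L^2$-cohomology of $X_0$ was not known in general dimension.

We use no theorem of \cite{MN}, but we follow its plan: pass to a tubular
neighborhood, and compute in an ambient space made of Euclidean pieces. The
new point is to ask for much less than a normal form. At distance $r$ from
a singular point, integrating a form gains a factor $r$, so a distortion
$r^{-\eps}$ of the metric is harmless. Up to such a distortion, we show
that the ambient space is a cone over {\em finitely many} cubes, with a
diagonal metric whose coefficients change little from one cube to the next.
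The construction rests on Valette's regular vector theorem \cite{V05,V23}.
On the cubes, an interpolation in the manner of Whitney \cite{Wh} turns
$d\eta=\omega$ into a finite system of ordinary differential equations in
$r$. We solve that system by radial integration, as Cheeger does on a cone.

The method stops short of two things. It does not treat non-isolated
singularities, near which the distortion need not be dominated by the gain.
It also does not decide when the minimal and maximal extensions of $d$
agree.

The paper is organized as follows. Section \ref{sec.basic} fixes the
notation and recalls what we need about subanalytic sets. Section
\ref{sec.cubes} constructs the cubical models. Section \ref{sec.Poincare}
deduces a Poincar\'e lemma with estimates, valid up to finite codimension.
We prove \eqref{eq.Weyl} and \eqref{eq.uniform} in Section \ref{sec.Weyl},
and discuss the index in the last section.

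\section{Basic definitions}\label{sec.basic}

This section concerns the $L^2$ de Rham complex, definable sets and tubular
neighborhoods. General references are \cite{BL}, \cite{DM} and \cite{Fe},
respectively.

\subsection{The de Rham complex}
Let $Y$ be a Riemannian manifold with a positive weight $w$. We write
$L^2(Y)$ for the forms that are square integrable against $w\,d\vol$. The
operator $d_{\max}$ is defined on all $u\in L^2$ whose distributional
differential is in $L^2$. The operator $d_{\min}$ is the closure of $d$ on
smooth compactly supported forms. For either choice, $D=d+d^*$ is
self-adjoint on $\dom d\cap\dom d^*$, and
$\|Du\|^2=\|du\|^2+\|d^*u\|^2$. Multiplication by a bounded Lipschitz
function preserves $\dom D$.

Let $N_k(\lambda)$ be the supremum of the dimensions of the spaces of
$k$-forms in $\dom D$ on which $\|Du\|^2\le\lambda\|u\|^2$. Then $D$ has
compact resolvent exactly when all these numbers are finite, and in that
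case they count the eigenvalues of $D^2$.

\begin{definition}\label{def.acyclic}
A pair $(Y,Y')$ of open sets, $Y\subset Y'$, is {\em
$(\nu,\Theta)$-acyclic} if the following holds in each degree. The closed
forms in $L^2(Y')$ contain a linear subspace $E$ of codimension at most
$\nu$, and there is a linear map $G:E\to L^2(Y)$ with
\[
 dG\omega=\omega\vert_Y,\qquad
 \|G\omega\|_{L^2(Y)}\le\Theta\|\omega\|_{L^2(Y')} .
\]
\end{definition}

We do not require $E$ to be closed. In degree zero, the condition says that
the elements of $E$ vanish on $Y$. Passing to an equivalent metric or weight
changes $\Theta$ by a bounded factor, and dilating the metric by $\ell$
multiplies $\Theta$ by $\ell$. Recall also that locally bi-Lipschitz
homeomorphisms commute with $d$ on forms $u$ with $u,du\in L^2_{\rm loc}$.

\subsection{Definable sets}
We call a set or a map {\em definable} if it is globally subanalytic. This
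includes semialgebraic sets and compact subanalytic sets. The class is
stable under first order constructions and admits definable choice. We use
three standard facts; see \cite{DM} for the first two and \cite[Ch.~5]{YC}
for the third.
\begin{enumerate}[(D1)]
\item A definable map on an open set is $C^1$ outside a closed definable
set with empty interior.
\item A definable function of $r\in(0,1)$ is $C^1$ and monotone for small
$r$. If it is positive, it is asymptotic to $cr^e$ for some $c>0$ and some
rational $e$.
\item For a definable family of sets of dimension $\le n$, the part of any
member in a ball of radius $R$ can be covered by $C(R/\ell)^n$ balls of
radius $\ell\le R$, with $C$ depending only on the family.
\end{enumerate}

The one deep result that we need is the regular vector theorem of Valette.
It appears in \cite{V05}, and in this form for families in \cite{V23}.

\begin{theorem}\label{thm.Valette}
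Let $(H_p)$ be a definable family of subsets of $\RR^N$ with empty
interior. There are constants $L,m$, a definable family of
$L$-bi-Lipschitz homeomorphisms $h_p$ of $\RR^N$, and $m$ definable
families of $L$-Lipschitz functions $\RR^{N-1}\to\RR$ whose graphs cover
$h_p(H_p)$ for every $p$.
\end{theorem}

Dependence on a parameter is controlled by the next lemma.

\begin{lemma}\label{lemma.speed}
Let $Q$ be a compact box and $F:(0,1/2]\times Q\to\RR$ a bounded definable
function that is $L$-Lipschitz in $q\in Q$. Then, for small $r$, the
function $F(r,q)$ is locally Lipschitz and $|\partial_rF|\le1/r$ almost
everywhere.
\end{lemma}

\begin{proof}
By (D1), $F$ is $C^1$ outside a closed definable set $Z$ with empty
interior. For all but finitely many $r$, the slice $Z_r$ has empty
interior. At such $r$, the function $F(\cdot,q)$ is continuous for a dense
set of $q$. The Lipschitz bound in $q$ then makes $F$ jointly continuous.

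Suppose that, for arbitrarily small $r$, there is $q$ with $(r,q)\notin Z$
and $|\partial_rF|>1/r$. Then this is so for all small $r$, and we can
choose $q=q(r)$ definably. Put $f(r)=F(r,q(r))$. For small $r$ we get
$1/r<|f'(r)|+L|q'(r)|$. The right side is integrable at $0$, since $f$ and
the coordinates of $q$ are bounded and monotone. This is a contradiction.

So $F$ is continuous and its gradient is locally bounded off $Z$. Almost
every line meets $Z$ in a finite set, hence $F$ is locally Lipschitz.
\end{proof}

\subsection{Tubular neighborhoods}
Let $Y\subset\RR^N$ be a smooth submanifold of dimension $n$. For $y\in Y$,
let $\reach(y)$ be the supremum of the $s\le1$ such that
$B(y,s)\cap\overline Y\subset Y$ and every point of $B(y,s)$ has a unique
nearest point in $\overline Y$. This function is positive and Lipschitz,
and it is definable if $Y$ is. Its inverse bounds the second fundamental
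form \cite[\S4]{Fe}. By (D2), there is $A$ such that
\begin{equation}\label{eq.reach}
 \reach(y)\ge\dist(y,\Sigma)^A\qquad\text{for $y\in X_0$ near $\Sigma$.}
\end{equation}

Call a smooth function $\tau>0$ on an open set $W\subset Y$ {\em
admissible} if $|d\tau|\le1$ and $\tau\le\reach/10$. Then
\[
 T(W,\tau)=\{y+v:\ y\in W,\ v\perp T_yY,\ |v|<\tau(y)\}
\]
is open in $\RR^N$, and $\pi(y+v)=y$ is the nearest point projection. If
$W$ carries a weight $w$, we give the tube the weight
$(w\tau^{n-N})\circ\pi$.

\begin{lemma}\label{lemma.tube}
Let $W\subset W'$, and let $2\tau$ be admissible on $W'$. If
$\big(T(W,\tau),T(W',2\tau)\big)$ is $(\nu,\Theta)$-acyclic, then $(W,W')$
is $(\nu,C\Theta)$-acyclic, with $C=C(N)$.
\end{lemma}

\begin{proof}
We have $|D\pi|\le2$, and the Jacobian of $(y,v)\mapsto y+v$ is bounded
above and below. Hence $\pi^*:L^2(W')\to L^2(T(W',2\tau))$ is bounded.

Let $\Pi_y$ be the orthogonal projection onto the normal space at $y$. For
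$\theta\in\RR^N$ with $|\theta|<1/2$, put
$s_\theta(y)=y+\tau(y)\Pi_y\theta$. Let $\pi_*\eta$ be the average of
$s_\theta^*\eta$ over $\theta$. Admissibility gives $|Ds_\theta|\le C$. For
fixed $y$, the point $s_\theta(y)$ is distributed in the normal ball with
density at most $C\tau^{n-N}$. By the Cauchy--Schwarz inequality,
$\pi_*:L^2(T(W,\tau))\to L^2(W)$ is bounded. Both $\pi^*$ and $\pi_*$
commute with $d$ on smooth forms, and therefore in general by
mollification. Since $\pi s_\theta$ is the identity, $\pi_*\pi^*=1$. So
$\pi_*G\pi^*$ has the required properties on $(\pi^*)^{-1}E$.
\end{proof}

\section{Cubical models}\label{sec.cubes}

In this section all objects depend definably on a parameter, which we omit
from the notation. We fix a definable function $t$ of the parameter, with
values in $(0,1/2]$. Constants may depend on the family and on $\eps$, but
never on the parameter. For points $q$ of a box, $|q|$ is the maximum norm.

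\subsection{Construction of the model}
The next proposition replaces a normal form for the metric. Its essential
feature is that the number of unit cubes does not depend on $t$.

\begin{proposition}\label{prop.grid}
Let $R,\eps>0$. Consider finitely many definable families of functions
$\varphi:\RR^N\to[0,M]$ with Lipschitz constants at most $Mt^{-B}$, where
$M$ and $B$ are constants. Then there are a fixed box
$Q=\prod_{i=1}^N[0,k_i]$ with $k_i\in\mathbb N$, a definable family of
bi-Lipschitz embeddings $\Psi:Q\to\RR^N$ with
$B(0,R)\subset\Psi(Q)\subset B(0,C)$, and definable functions
$\ell_1,\dots,\ell_N$ on $Q$, such that:
\begin{enumerate}[(i)]
\item $t^C\le\ell_i\le C$, and almost everywhere
$C^{-1}\sum\ell_i^2v_i^2\le|D\Psi\,v|^2\le C\sum\ell_i^2v_i^2$;
\item $\ell_i(q)\le Ct^{-\eps}\ell_i(q')$ if $|q-q'|\le1$;
\item $|\varphi\Psi(q)-\varphi\Psi(q')|\le1$ if $|q-q'|\le1$, for each of
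the given $\varphi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Fix a rational
$\eps'\in(0,\eps/3]$.

{\em Step 1: graphs.} Let $H$ be the union of the boundaries of the open
sets $\{\varphi<j/10\}$, for all given $\varphi$ and all integers
$0\le j\le10M+1$. It has empty interior. On a connected set that misses
$H$, each $\varphi$ oscillates by at most $1/10$.

Apply Theorem \ref{thm.Valette} to $H$, and normalize $h(0)=0$. We may
replace $\varphi$ by $\varphi h^{-1}$ and $R$ by $LR$, provided we compose
$\Psi$ with $h^{-1}$ at the end. After ordering and truncating the graphs,
we have uniformly Lipschitz functions
\[
 -R=\xi_0\le\xi_1\le\dots\le\xi_m=R\qquad\text{on }\RR^{N-1}.
\]
Each $\varphi$ oscillates by at most $1/10$ on every vertical segment
between consecutive graphs.

Now replace $\xi_j$ by $\xi_j+j\mu$, where $\mu=t^{B'}$. We choose the
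integer $B'$ so large that a displacement by $m\mu$ changes each $\varphi$
by at most $1/10$. The vertical oscillations are then at most $3/10$, and
every gap $u=\xi_{j+1}-\xi_j$ satisfies $\mu\le u\le2R+1$.

{\em Step 2: making adjacent gaps comparable.} Choose an integer $\nu$ with
$\mu t^{-\nu\eps'}\ge2R+1$ for all $t\le1/2$. For a band of height $u$, put
\[
 u_s=\min(u,\mu t^{-s\eps'}),\qquad 0\le s\le\nu .
\]
Thus $u_0=\mu$ and $u_\nu=u$. Cut the band into $2\nu+2$ bands with heights
proportional to $u_0,\dots,u_\nu,u_\nu,\dots,u_0$. These heights are
$uu_s/S$, where $S=2\sum_s u_s$ lies between $2u$ and $(2\nu+2)u$. So they
are comparable to the $u_s$. They are uniformly Lipschitz functions of $u$,
because $u_s\le u\le S$ and the derivatives of $u_s$ and $S$ are bounded.
The first and last heights are comparable to $\mu$ in every band.

We obtain uniformly Lipschitz functions $\zeta_0<\dots<\zeta_k$. Their gaps
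$\gamma_j=\zeta_{j+1}-\zeta_j$ satisfy
\begin{equation}\label{eq.gaps}
 \mu/C\le\gamma_j\le C,\qquad \gamma_{j\pm1}\le Ct^{-\eps'}\gamma_j .
\end{equation}

{\em Step 3: the base.} Choose an integer $s_0$ such that
$t^{s_0\eps'}\le\gamma_j\le t^{-s_0\eps'}$ always holds. Let $\theta$ be
the piecewise affine function with $\theta(t^{s\eps'})=s_0+s$ for the
integers $|s|\le s_0$. It is definable and uniformly bounded, and its
Lipschitz constant is at most $Ct^{-s_0\eps'}$. Apply the induction
hypothesis on $\RR^{N-1}$ to the functions
\[
 y\mapsto5\,\varphi(y,\zeta_j(y)),\qquad y\mapsto\theta(\gamma_j(y)).
\]
It gives $Q'$, $\Psi'$ and $\ell_1,\dots,\ell_{N-1}$. Put
$Q=Q'\times[0,k]$. For $j\le q_N\le j+1$ and $y=\Psi'(q')$, define
\[
 \Psi(q',q_N)=\big(y,\ \zeta_j(y)+(q_N-j)\gamma_j(y)\big),\qquad
 \ell_N(q',q_N)=\gamma_j(y).
\]
In the second formula we take $j=\min(\lfloor q_N\rfloor,k-1)$.

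The differential of the last coordinate is $\ell_N\,dq_N+O(|dy|)$, which
proves (i). When $q'$ moves by at most $1$, so does $\theta(\gamma_j)$, and
hence $\gamma_j$ changes by a factor at most $t^{-2\eps'}$. Together with
\eqref{eq.gaps}, this proves (ii). Finally, two points at distance at most
$1$ lie in bands adjacent to one graph $\zeta_j$. Passing through that graph
changes $\varphi$ by at most $3/10+1/5+3/10<1$, which proves (iii).
\end{proof}

We shall apply the proposition in the following form.

\begin{corollary}\label{cor.pair}
Let $T\subset T'\subset B(0,R)$ be definable families of open sets such
that $T'$ contains the $t^B$-neighborhood of $T$. Then $\Psi$ can be chosen
to satisfy (i), (ii) and the following. Let $U$ be the interior of the
union of the closed unit cubes of $Q$ that meet $\Psi^{-1}(T)$, and let
$U'$ be its open $2$-neighborhood. Then
\[
 \Psi^{-1}(T)\subset U,\qquad U'\subset Q,\qquad\Psi(U')\subset T' .
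\]
\end{corollary}

\begin{proof}
Take $\varphi=5\min(1,t^{-B}\dist(\cdot,T))$. By (iii), a point of $Q$
within distance $4$ of $\Psi^{-1}(T)$ has $\varphi\Psi\le4$, so it is mapped
into $T'$. Such a point is not on $\partial Q$, since $T'$ lies in the
interior of $\Psi(Q)$. The assertions follow.
\end{proof}

\subsection{A homotopy operator}
We now define the interpolation. For $f\in L^2_{\rm loc}(\RR)$, let $pf$ be
the piecewise affine function whose value at $j+1/2$ is $\int_j^{j+1}f$,
for each $j\in\mathbb Z$. For a $1$-form $dF$, put
\[
 p(dF)=d(pF),\qquad \kappa(dF)=F-pF ,
\]
and let $\kappa$ vanish on functions. Since $p1=1$, these definitions do
not depend on the primitive $F$. Both $p$ and $\kappa$ have bounded kernels
supported in $|q-q'|\le3/2$. They satisfy $dp=pd$ and
$d\kappa+\kappa d=1-p$.

Let $p_i$ and $\kappa_i$ be these operators in the variable $q_i$ of
$\RR^N$. Here $\kappa_i$ acts after $dq_i$ has been moved to the front. Put
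\[
 P=p_1\cdots p_N,\qquad K=\sum_{i=1}^Np_1\cdots p_{i-1}\kappa_i .
\]
We also let $P$ and $K$ act, in the variables $q$, on forms on
$J\times\RR^N$, where $J$ is an interval.

\begin{lemma}\label{lemma.homotopy}
Let $U$ be a bounded open union of unit cubes as above, and $U'$ its open
$2$-neighborhood.
\begin{enumerate}[(a)]
\item If $\omega\in L^2_{\rm loc}$ is closed on $U'$, then $P\omega$ is
closed and $\omega=dK\omega+P\omega$ on $U$. The same holds on $J\times U'$
and $J\times U$.
\item The forms $P\omega\vert_U$, for $\omega$ a form in $q$, make up a
$d$-invariant space $V$. Its dimension is bounded in terms of $N$ and the
diameter of $U$.
\item Let $\|\sum\omega_Idq_I\|^2=\sum\int w_I^2|\omega_I|^2$. Suppose that
$w_I(q)\le\Lambda w_I(q')$ for $|q-q'|\le3$, and that
$w_{I\smallsetminus i}\le\mu w_I$ for $i\in I$. Then
\[
 \|P\omega\|_U\le C_N\Lambda\|\omega\|_{U'},\qquad
 \|K\omega\|_U\le C_N\Lambda\mu\|\omega\|_{U'} .
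\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each $p_i$ commutes with the differential in the other variables, and each
$\kappa_i$ anticommutes with it. So $dp_i=p_id$ and
$d\kappa_i+\kappa_id=1-p_i$, and the sum $dK+Kd$ telescopes to $1-P$. The
values of $P\omega$ and $K\omega$ at $q$ depend only on $\omega$ within
distance $3/2$ of $q$. This gives (a).

The range of $P$ consists of combinations of products of translates of one
hat function and one step form. This gives (b).

Both operators are bounded on unweighted $L^2$. The operator $P$ preserves
the index $I$, and $K$ removes one element from it. Estimating on each unit
cube and summing gives (c).
\end{proof}

\section{The Poincar\'e lemma}\label{sec.Poincare}

We solve $d\eta=\omega$ first on small balls away from $\Sigma$, then at a
point of $\Sigma$, and finally glue the solutions. In this section we use
the induced metric, as we may.

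\subsection{Away from the singular points}
We keep the conventions of Section \ref{sec.cubes} on families.

\begin{proposition}\label{prop.local}
Let $Y$ be a definable family of smooth submanifolds of $\RR^N$. Let $W$ be
a definable family of open sets of diameter at most $M\ell$, where
$\ell\in(0,1]$ is definable, and let $W^+$ be the $\ell$-neighborhood of
$W$. Assume that $\reach\ge t^A$ on $Y\cap W^+$. Then, for each $\eps>0$,
the pair $(Y\cap W,Y\cap W^+)$ is $(C,C\ell t^{-\eps})$-acyclic.
\end{proposition}

\begin{proof}
Put $\tau=\ell t^A/20$, $T=T(Y\cap W,\tau)$ and $T'=T(Y\cap W^+,2\tau)$. Let
$x$ be within $\tau/10$ of a point of $T$ lying over $y$. Then
$|x-\pi x|\le|x-y|<1.1\tau$ and $|\pi x-y|<\ell$, so $x\in T'$. After a
translation and a dilation by $1/\ell$, the pair $(T,T')$ therefore
satisfies the hypothesis of Corollary \ref{cor.pair}.

Take $\Psi$ from that corollary, with a small $\eps_1$ in place of $\eps$.
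By (i), the norm of a form is equivalent to the norm of its pull-back
defined by the weights
\[
 w_I=\prod_i\ell_i^{1/2}\prod_{i\in I}\ell_i^{-1}.
\]
Lemma \ref{lemma.homotopy}(c) applies with $\mu=C$ and, by (ii), with
$\Lambda=Ct^{-2N\eps_1}$. Let $E$ consist of the closed forms $\omega$ on
$T'$ with $P\Psi^*\omega=0$ on $U$. It has bounded codimension, and
$\Psi^*\omega=dK\Psi^*\omega$ on $U$ for $\omega\in E$. So the rescaled pair
is $(C,Ct^{-2N\eps_1})$-acyclic. Choose $2N\eps_1\le\eps$, undo the
dilation, and apply Lemma \ref{lemma.tube}.
\end{proof}

\subsection{At a singular point}
Assume that $0\in\Sigma$, and put $X(\varrho)=X_0\cap B(0,\varrho)$. We give
these sets the weight $|x|^a$, where $a\in\RR$ is fixed. The following
proposition is the main step of the paper.

\begin{proposition}\label{prop.vertex}
For each $\eps>0$ and $\vartheta>1$, there is $C$ such that
$(X(\varrho),X(\vartheta\varrho))$ is $(C,C\varrho^{1-\eps})$-acyclic for
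all small $\varrho$.
\end{proposition}

\begin{proof}
{\em Step 1: passing to a tube.} The map $x\mapsto(|x|,x)$ is bi-Lipschitz,
and smooth away from $0$. So we may assume that, near $0$, the set $X$ lies
in the cone $\{(r,z)\in\RR\times\RR^N:|z|=r\}$, and that
$X(\varrho)=X_0\cap\{r<\varrho\}$.

By \eqref{eq.reach}, we can choose an integer $A\ge2$ and $r_0>0$ such that
$2\tau$ is admissible on $X(r_0)$, where $\tau=r^A$. Put
$T=T(X(r_0),\tau)$ and $T'=T(X(r_0),2\tau)$. On $T'$, the ratio of $r$ to
$r\circ\pi$ tends to $1$ as $r\to0$. The weight on the tube is thus
comparable to $r^b$, where $b=a+A(n-N-1)$. By Lemma \ref{lemma.tube}, it is
enough to show that
\[
 \big(T\cap\{r<\varrho\},\ T'\cap\{r<\varrho\}\big)
\]
is $(C,C\varrho^{1-\eps})$-acyclic for this weight.

{\em Step 2: the model.} Write $z=ry$, and let $T_r\subset T'_r$ be the
slices of the tubes in the variable $y$. For small $r$ they lie in
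$B(0,2)$, where the Euclidean metric is equivalent to $dr^2+r^2|dy|^2$. As
in the previous proof, $T'_r$ contains the $r^A$-neighborhood of $T_r$.

Apply Corollary \ref{cor.pair} with parameter $t=r$, with $R=2$, and with a
small $\eps_1$. The set $U$ is independent of $r$ for small $r$, since there
are finitely many cubes and each meets $\Psi_r^{-1}(T_r)$ for a definable
set of $r$. The maps $\Psi_r$ are uniformly bounded and uniformly
Lipschitz, so Lemma \ref{lemma.speed} gives $|\partial_r\Psi_r|\le C/r$. By
(i), their inverses have Lipschitz constant at most $Cr^{-C}$ on $B(0,2)$.

Hence $(r,q)\mapsto(r,\Psi_r(q))$ is a locally bi-Lipschitz embedding of
$(0,\varrho)\times U'$ into $T'$. The image of $(0,\varrho)\times U$
contains $T\cap\{r<\varrho\}$. Because $r|\partial_r\Psi_r|\le C$, the
pulled back metric is uniformly equivalent to
\[
 dr^2+r^2\sum_i\ell_i^2\,dq_i^2 .
\]
The coefficients of $dq_I$ and of $dr\wedge dq_I$ are therefore both
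measured in $L^2(dr\,dq)$ with the factor
\[
 w_I=r^{b/2}\prod_i(r\ell_i)^{1/2}\prod_{i\in I}(r\ell_i)^{-1}.
\]

Put $\delta=2N\eps_1$. Lemma \ref{lemma.homotopy}(c) applies for each $r$,
with $\Lambda=Cr^{-\delta}$ and $\mu=Cr$. Thus a closed form $\omega$ on
$(0,\varrho)\times U'$ satisfies, on $(0,\varrho)\times U$,
\begin{equation}\label{eq.KP}
 \omega=dK\omega+P\omega,\qquad
 \|r^{\delta-1}K\omega\|+\|r^\delta P\omega\|\le C\|\omega\| .
\end{equation}
Here $P\omega=\alpha(r)+dr\wedge\beta(r)$, where $\alpha$ and $\beta$ take
values in the finite dimensional space $V$. This space does not depend on
$r$.

{\em Step 3: the norms on $V$.} Let $c$ be a unit cube of $U$. By (D2), the
value of $w_I$ at the center of $c$ is comparable to a power $r^{e(c,I)}$.
By (ii), $w_I$ differs from this power on $c$ by a factor at most
$Cr^{-\delta}$. Put
\[
 |v|_r^2=\sum_{c,I}r^{2e(c,I)}\int_c|v_I|^2,\qquad v\in V.
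\]
Let $V_e$ consist of the $v$ such that $v_I$ vanishes on $c$ whenever
$e(c,I)<e$. Choose a basis $(v_j)$ adapted to this finite filtration, and
let $e_j$ be the largest $e$ with $v_j\in V_e$. We claim that
\begin{equation}\label{eq.basis}
 C^{-1}\sum|x_j|r^{e_j}\le\Big|\sum x_jv_j\Big|_r\le C\sum|x_j|r^{e_j}.
\end{equation}
The upper bound is clear. For the lower bound, note that the functional
$x_j$ vanishes on $V_e$ for $e>e_j$. It is therefore bounded by the norms
$\|v_I\|_{L^2(c)}$ with $e(c,I)\le e_j$, and this proves the claim.

{\em Step 4: radial integration.} Write $\beta=\sum\beta_j(r)v_j$ and
$m_j=e_j+2\delta$. After increasing $\delta$ slightly, we may assume that no
$m_j$ equals $1/2$. By \eqref{eq.KP} and \eqref{eq.basis}, we have
$\|r^{m_j}\beta_j\|_{L^2(0,\varrho)}\le C\|\omega\|$. Define
\begin{equation}\label{eq.sigma}
 \sigma_j(r)=\int_0^r\beta_j\ \text{ if }m_j<\tfrac12,\qquad
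 \sigma_j(r)=\int_\varrho^r\beta_j\ \text{ if }m_j>\tfrac12 .
\end{equation}
Hardy's inequality gives
$\|r^{m_j-1}\sigma_j\|\le2|2m_j-1|^{-1}\|r^{m_j}\beta_j\|$. So the form
$\sigma=\sum\sigma_jv_j$ satisfies
$\|r^{3\delta-1}\sigma\|\le C\|\omega\|$.

The form $P\omega-d\sigma$ is closed and has no $dr$ component. It is
therefore independent of $r$, that is, it is a {\em constant} element
$\Gamma\omega$ of $V$. Put $G\omega=K\omega+\sigma$. Then
\[
 \omega=dG\omega+\Gamma\omega,\qquad
 \|G\omega\|\le C\varrho^{1-3\delta}\|\omega\| ,
\]
provided $3\delta<1$. We take $E=\ker\Gamma$, whose codimension is at most
$\dim V$, and choose $\eps_1$ so that $3\delta<\min(\eps,1)$.
\end{proof}

\begin{remark}\label{rem.weights}
The model, the space $V$ and the basis $(v_j)$ do not depend on $a$.
Changing $a$ shifts all the $e_j$ by the same amount. For fixed $\delta$ and
$\varrho$, the exponent $a$ thus enters the formulas for $G$ and $\Gamma$
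only through the choices in \eqref{eq.sigma}. These choices change at
finitely many values of $a$.
\end{remark}

\subsection{Gluing}
The next lemma is the \v Cech--de Rham argument \cite{BT} with estimates.
McGowan \cite{Mc} used that argument to bound eigenvalues on forms.

Let $Y\subset Y'$ be open subsets of an $n$-dimensional submanifold of
$\RR^N$. Let $B(x_i,\ell_i)$, $i\in\mathcal I$, be finitely many balls that
cover $Y$. For $0\le j\le n+1$ and $S\subset\mathcal I$, put
\[
 B_i^j=B(x_i,(2+j)\ell_i),\qquad Y_S^j=Y'\cap\bigcap_{i\in S}B_i^j .
\]

\begin{lemma}\label{lemma.Cech}
Let $m$ and $\theta_i\ge1$ be given. Suppose that each $B_i^{n+1}$ meets at
most $m$ of the others. Suppose that $\ell_i\le m\ell_{i'}$ and
$\theta_i\le m\theta_{i'}$ for any two that meet. Suppose finally that
$(Y_S^j,Y_S^{j+1})$ is $(m,m\ell_i\theta_i)$-acyclic whenever $i\in S$ and
$j\le n$. Then $(Y,Y')$ is
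$(C|\mathcal I|,\,C\max_i\ell_i\theta_i^n)$-acyclic, with $C=C(m,n)$.
\end{lemma}

\begin{proof}
Let $\omega$ be a closed $k$-form on $Y'$. Let $\partial$ be the \v Cech
differential on alternating cochains, which commutes with $d$. Put
$\eta^{-1}=\omega$. For $j=0,\dots,k$, we define cochains $\eta^j$ of
$(k-1-j)$-forms on the sets $Y_S^{n-j}$, $|S|=j+1$, by solving
\[
 d\eta^j=\partial\eta^{j-1}.
\]
The right side is closed, so this is possible after imposing at most $m$
linear conditions on $\omega$ for each $S$. In all there are at most
$C|\mathcal I|$ conditions. For $j=k$, the equation says that
$\partial\eta^{k-1}=0$. This finishes the proof if $k=0$. Near the ball of
index $i$, the norm of $\eta^j$ is at most $C(\ell_i\theta_i)^{j+1}$ times
the norm of $\omega$ on a bounded number of neighboring balls.

Choose a partition of unity $(\chi_i)$ on $Y$ with $\chi_i$ supported in
$B_i^0$ and $|d\chi_i|\le C/\ell_i$. Put
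$(H\zeta)_S=\sum_i\chi_i\zeta_{iS}$, so that $\partial H\zeta=\zeta$ when
$\partial\zeta=0$. On $Y$, define by descending induction
\[
 \tilde\eta^{\,k-1}=\eta^{k-1},\qquad
 \tilde\eta^{\,j-1}=\eta^{j-1}-dH\tilde\eta^{\,j}\quad(j\ge1).
\]
Then $d\tilde\eta^{\,j}=d\eta^j$ and $\partial\tilde\eta^{\,j}=0$ for all
$j$. Moreover,
\[
 (dH\tilde\eta^{\,j})_S=\sum_id\chi_i\wedge\tilde\eta^{\,j}_{iS}
 +(H\partial\eta^{j-1})_S .
\]
It follows inductively that the local norms of $\tilde\eta^{\,j}$ are at
most $C\ell_i^{j+1}\theta_i^k$ times those of $\omega$. The cochain
$\tilde\eta^{\,0}$ is a globally defined primitive of $\omega$ on $Y$.
Summing the squares of the local bounds gives the estimate.
\end{proof}

We can now count the obstructions near a singular point.

\begin{proposition}\label{prop.count}
There is $C$ such that $(X(s),X(2s))$ is $(Cs^{n/2}h^{-n},\,Ch)$-acyclic
for all small $s$ and all $h>0$ with $(n+3)h^2\le s$.
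\end{proposition}

\begin{proof}
Put $\varrho=h^2$ and $\ell(x)=h|x|^{1/2}/(2n+6)$. Choose a maximal set of
points $x_i$ in $X\cap\{\varrho\le|x|\le s\}$ such that
$|x_i-x_{i'}|\ge\min(\ell(x_i),\ell(x_{i'}))$ for $i\ne i'$. Put
$\ell_i=\ell(x_i)$ and $\theta_i=|x_i|^{-1/(2n)}$. Add one more ball, with
$x_0=0$, $\ell_0=\varrho$ and $\theta_0=\varrho^{-1/(2n)}$.

The balls $B(x_i,\ell_i)$ cover $X(s)$. For $i\ne0$, the ball $B_i^{n+1}$
has radius at most $|x_i|/2$. So the overlap and comparability hypotheses of
Lemma \ref{lemma.Cech} hold, and all the balls lie in $B(0,2s)$. By (D3),
the shell $r\le|x|\le2r$ contains at most $Cr^{n/2}h^{-n}$ of the centers.
Summing over dyadic $r$ gives $|\mathcal I|\le Cs^{n/2}h^{-n}$.

For $S=\{0\}$, the acyclicity hypothesis is Proposition \ref{prop.vertex}
with $\eps=1/(2n)$. Any other $S$ contains some $i\ne0$, and the weight is
constant on $B_i^{n+1}$ up to a bounded factor. The intersections of a
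bounded number of balls form a definable family. So the hypothesis follows
from \eqref{eq.reach} and Proposition \ref{prop.local}, with $t=|x_i|$ and
$\ell=\min_{i'\in S}\ell_{i'}$. Since $\ell_i\theta_i^n\le h$ for all $i$,
Lemma \ref{lemma.Cech} gives the result.
\end{proof}

\section{A Weyl type theorem}\label{sec.Weyl}

Fix a smooth function $\rho>0$ on $X_0$ comparable to
$\dist(\cdot,\Sigma)$, and fix $a\in\RR$. We give $(X_0,g)$ the weight
$\rho^a$. The operator $D$ is formed from either $d_{\max}$ or $d_{\min}$.
We first show that a small neighborhood of $\Sigma$ carries few eigenvalues.

\begin{lemma}\label{lemma.few}
There is $C$ with the following property. Let $s$ be small and
$\lambda\ge\lambda_0(s)$. Then the $k$-forms in $\dom D$ supported within
distance $s$ of $\Sigma$ contain a subspace of codimension at most
$C(s\lambda)^{n/2}$ on which $\|Du\|^2\ge2\lambda\|u\|^2$.
\end{lemma}

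\begin{proof}
We work at one point of $\Sigma$ and begin with $d_{\max}$. Apply
Proposition \ref{prop.count} twice. After imposing $Cs^{n/2}h^{-n}$ linear
conditions on $u$, we have
\[
 du=d\eta\ \text{ on }X(4s),\qquad u-\eta=d\zeta\ \text{ on }X(2s),
\]
with $\|\eta\|\le Ch\|du\|$ and $\|\zeta\|\le Ch(\|u\|+\|\eta\|)$. Let
$\chi$ be a smooth cutoff supported in $B(0,2s)$ and equal to $1$ on
$B(0,3s/2)$. Then $\chi\zeta\in\dom d_{\max}$, and so
\[
 \|u\|^2=\langle u,\eta\rangle+\langle d^*u,\chi\zeta\rangle
 \le Ch\|u\|\|Du\|+Ch^2\|Du\|^2 .
\]
Hence $\|u\|\le C_1h\|Du\|$. Take $h=(2C_1^2\lambda)^{-1/2}$.

Now consider $d_{\min}$. If $X_0$ is oriented, then $u\mapsto\rho^a{*u}$ is
unitary onto the $L^2$ space with weight $\rho^{-a}$. Up to signs, it carries
$d_{\min}^*$ to $d_{\max}$ and $d_{\min}$ to $d_{\max}^*$. So the first
case applies.

In general we pull $u$ back to the orientation cover, which is a space of
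the same kind. To see this, embed the cover as the set of pairs
$(x,f(x)\xi)$. Here $\xi$ is a unit $n$-vector tangent to $X_0$ at $x$, and
$f(x)=\prod_{y\in\Sigma}|x-y|^{2A}$. By \eqref{eq.reach}, the map $f\xi$ has
bounded derivative when $A$ is large. The induced metric is then equivalent
to the lifted one, and taking the closure adds only finitely many points.
\end{proof}

We are ready to prove the main result.

\begin{theorem}\label{thm.Weyl}
Let $X$ be a compact subanalytic set with isolated singularities, as in the
introduction. For every $a\in\RR$, and for both $d_{\max}$ and $d_{\min}$,
the operator $D$ has compact resolvent, and
\[
 \lim_{\lambda\to\infty}\lambda^{-n/2}N_k(\lambda)=c_{n,k}\vol_g(X_0),
 \qquad0\le k\le n .
\]
\end{theorem}

\begin{proof}
The volume of $X_0$ is finite, since $X_0$ is bounded and definable. Fix a
small $s$. Choose smooth functions with $\chi_0^2+\chi_1^2=1$, where
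$\chi_0$ is supported within distance $s$ of $\Sigma$ and $\chi_1$ has
compact support in $X_0$. Choose a compact domain $M_s\subset X_0$ with
smooth boundary whose interior contains the support of $\chi_1$.

Let $N_k^s$ be the counting function of the Dirichlet problem for $D^2$ on
$k$-forms on $M_s$. By the classical Weyl law,
$N_k^s(\lambda)\sim c_{n,k}\vol(M_s)\lambda^{n/2}$. Extension by zero gives
$N_k\ge N_k^s$.

For $u\in\dom D$, ellipticity gives $\chi_1u\in H_0^1(M_s)$. Moreover,
\[
 \|D(\chi_0u)\|^2+\|D(\chi_1u)\|^2\le\|Du\|^2+C_s\|u\|^2 .
\]
Put $\lambda'=\lambda+C_s+1$. Require $\chi_0u$ to lie in the subspace given
by Lemma \ref{lemma.few} for $\lambda'$. Require $\chi_1u$ to be orthogonal
to the Dirichlet eigenforms with eigenvalue at most $\lambda'$. Then
$\|Du\|^2\ge(\lambda+1)\|u\|^2$. For large $\lambda$, we conclude that
\[
 N_k^s(\lambda)\le N_k(\lambda)\le N_k^s(\lambda')+C(s\lambda')^{n/2}.
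\]
In particular $N_k(\lambda)$ is finite. Divide by $\lambda^{n/2}$, let
$\lambda\to\infty$, and then let $s\to0$.
\end{proof}

The same arguments apply to smooth manifolds that degenerate. Here nothing
is assumed about the singularities of the limit.

\begin{theorem}\label{thm.family}
Consider a definable family of closed smooth $n$-dimensional submanifolds
$Y$ of the unit ball of $\RR^N$, and put $t=\min(1/2,\min_Y\reach)$. For
each $\eps>0$ there is $C$ such that every member of the family satisfies
\[
 N_k(\lambda)\le C\,(1+t^{-\eps}\lambda)^{n/2},\qquad\lambda\ge0 .
\]
\end{theorem}

\begin{proof}
For $\ell\le1$, cover $Y$ by the balls of radius $\ell$ centered on a
maximal $\ell$-separated subset. By (D3), there are at most $C\ell^{-n}$ of
them. Proposition \ref{prop.local} and Lemma \ref{lemma.Cech}, with
$\theta_i=t^{-\eps/(2n)}$, show that $(Y,Y)$ is
$(C\ell^{-n},C\ell t^{-\eps/2})$-acyclic. The first part of the proof of
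Lemma \ref{lemma.few}, with $\chi=1$, then gives
$\|u\|\le C_1\ell t^{-\eps/2}\|Du\|$ on a subspace of codimension at most
$C\ell^{-n}$. Take $\ell=\min\big(1,\,t^{\eps/2}/(2C_1\sqrt\lambda)\big)$.
\end{proof}

The compact nonsingular real algebraic manifolds of bounded degree in the
unit ball form such a family. This proves \eqref{eq.uniform}.

\section{The index}

We conclude with the consequences for index theory, stated for $d_{\max}$.
Write $D_a$ for the operator with weight $\rho^a$. Let $Z_a$ and $B_a$ be
the kernel and the range of $d_{\max}$, and put $H_a=Z_a/B_a$. Thus $H_0$ is
the $L^2$-cohomology of $X_0$. For $y\in\Sigma$, let $\mathcal L_{a,y}$ be
the complex of germs at $y$ of elements of $\dom d_{\max}$. It depends only
on $a$ and on the bi-Lipschitz type of the germ of $(X,y)$.

\begin{theorem}\label{thm.index}
Let $X$ be as in Theorem \ref{thm.Weyl}, and let $a\in\RR$.
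\begin{enumerate}[(a)]
\item The space $B_a$ is closed, and $H_a\simeq\ker D_a$ is finite
dimensional. The operator $D_a^+$ is Fredholm and defines a class in the
$K$-homology group $K_0(X)$. It has an invertible perturbation by an
operator of finite rank exactly when its index vanishes.
\item Each $\mathcal L_{a,y}$ has finite dimensional cohomology, and
\[
 \ind D_a^+=\chi_c(X_0)+\sum_{y\in\Sigma}\chi(\mathcal L_{a,y}),
\]
where $\chi_c$ is the Euler characteristic with compact supports.
\item In each degree, $\dim H_a$ is a step function of $a\in\RR$ with
finitely many jumps. Hence so is $\ind D_a^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Since $D_a$ has compact resolvent, the complex has closed range and a
Hodge decomposition with finite dimensional harmonic part \cite{BL}.
Lipschitz functions on $X$ preserve $\dom D_a$, have bounded commutators
with $D_a$, and are dense in $C(X)$. So $D_a$ defines a class in $K_0(X)$
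\cite{BJ}. The last assertion is true of every Fredholm operator.

(b) The forms in $\dom d_{\max}$ with compact support in $X_0$ make up a
subcomplex, and the quotient is $\bigoplus_y\mathcal L_{a,y}$. The
subcomplex computes $H_c^*(X_0)$, which is finite dimensional because $X_0$
is definable. The long exact sequence and (a) give both assertions.

(c) By Remark \ref{rem.weights}, removing finitely many points from $\RR$
leaves open intervals on each of which the maps $G$ and $\Gamma$ are given
by fixed formulas. Let $J$ be one of these intervals. The spaces $Z_a$ and
$B_a$ increase with $a$. Put $Z=\bigcup_{a\in J}Z_a$.

Suppose that $\omega\in Z$ and that $\Gamma\omega=0$ at every point of
$\Sigma$. Let $\chi$ be a fixed cutoff, equal to $1$ near $\Sigma$ and
supported where $G\omega$ is defined. Then $\omega-d(\chi G\omega)$ is closed
and has compact support in $X_0$. Let $Z'$ consist of those $\omega$ for
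which, in addition, this form has class zero in $H_c^*(X_0)$.

The space $Z'$ has finite codimension in $Z$, and $Z'\cap Z_a\subset B_a$
for every $a\in J$. Therefore
\[
 H_a\simeq(Z_a+Z')/(B_a+Z') .
\]
The images of $Z_a$ and $B_a$ in the finite dimensional space $Z/Z'$
increase with $a$. So each of them changes only finitely many times on $J$.
\end{proof}

\end{document}
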